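\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{notations}{Notations}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Stability of $N$ skyrmions in the energy space]{Asymptotic stability in the energy space of any number of Bloch skyrmions for the Landau-Lifshitz-Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

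\begin{document}

\begin{abstract}
We study the planar Landau-Lifshitz-Gilbert equation with exchange, Dzyaloshinskii-Moriya and Zeeman energies, for applied fields $h>h_c$, where $h_c<1$. Let $E_*$ be the energy of the Bloch skyrmion. We prove that every $H^1$ datum of degree $-N$ and energy at most $NE_*+\delta_*$ generates a global solution which resolves into $N$ skyrmions. The constant $\delta_*$ depends neither on $N$ nor on the damping. For $N=1$ the convergence is exponential, so that the skyrmion is asymptotically stable under perturbations which are small in $H^1$ only. For $N\ge2$ the configuration of the centers expands like $\log t$, rotates like $\log\log t$, and has a limit shape, which is a disc packing with critical moment of inertia.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Micromagnetic energy and skyrmions}

Chiral skyrmions are localized spin textures of non-zero degree, which appear in magnetic films without inversion symmetry. In physics they are treated as stable particles which repel each other. In this article we justify this picture for all times, for data of finite energy.

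The magnetization is a map $m:\R^2\to\Sp$, taken in one of the sets
\[
H^s_*=\{m:\ |m|=1\text{ a.e.},\ m-e_3\in H^s(\R^2,\R^3)\},\qquad s=1,2.
\]
We write $u=m-e_3$ and $\nabla=(\partial_1,\partial_2,0)$. With the Dzyaloshinskii-Moriya constant normalized to $1$ and an applied field $h>0$, the energy and the skyrmion number are
\[
E(m)=\int_{\R^2}\frac{|\nabla u|^2}{2}+u\cdot\nabla\times u+\frac h2|u|^2,\qquad
Q(m)=\frac1{4\pi}\int_{\R^2}m\cdot(\partial_1m\times\partial_2m).
\]
Both are continuous on $H^1_*$, the function $Q$ is integer valued, and $H^2_*$ is dense in $H^1_*$, see \cite{Melcher,SU}. Melcher \cite{Melcher} showed that $E$ has a minimizer of degree $-1$ when $h>1$.

\subsection{Chiral axisymmetric skyrmions}

In polar coordinates $(r,\psi)$, the Bloch skyrmion is $m_*=\sin\theta(r)e_\psi+\cos\theta(r)e_3$, where
\begin{equation}\label{ode}
\theta''+\frac{\theta'}r-\frac{\sin\theta\cos\theta}{r^2}+\frac{2\sin^2\theta}r-h\sin\theta=0,\qquad\theta(0)=\pi,\quad\theta(\infty)=0.
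\end{equation}
It has degree $-1$. Li and Melcher \cite{LM} proved its linear stability for $h\ge h_0$, with a large constant $h_0$. Its global minimality was recently obtained through calibrations, by Duan \cite{Duan} and by Li \cite{Li}; the model with easy-axis anisotropy is treated in \cite{DMSS}. We put
\[
k=\sqrt h,\qquad E_*=E(m_*),\qquad \cE(m)=E(m)+E_*Q(m),
\]
and we denote by $K_n,I_n$ the modified Bessel functions. The following statement collects what we need from these works.

\begin{prop}[\cite{Duan}]\label{static}
There is $h_c\in(\pi^2/16,1)$ such that the following holds for $h>h_c$.

(a) Problem \eqref{ode} has a unique decreasing solution of finite energy. The map $m_*$ is a smooth diffeomorphism from $\R^2$ onto $\Sp\setminus\{e_3\}$. For some $b>0$, we have $\theta\sim bK_1(kr)$ and $\theta'\sim bkK_1'(kr)$ as $r\to\infty$.

(b) Let $J=(\nabla m_*)\circ m_*^{-1}$, extended continuously by $J(e_3)=0$. There is $\gamma>0$ such that
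\begin{equation}\label{calib}
\cE(m)\ge\gamma\|\nabla m-J(m)\|_{L^2}^2\qquad\text{for all }m\in H^1_*.
\end{equation}
\end{prop}

Part (a) is contained in \cite[Theorem 1.2 and Lemma 2.2]{Duan}, where the numerical value $h_c\approx0.729$ is also reported. Inequality \eqref{calib} is stated there in degree $-1$, so let us explain why it holds in every degree. By \cite[Section 4 and Lemma 5.1]{Duan}, on $\{m\ne\pm e_3\}$ the energy density, taken modulo an exact divergence, is at least
\[
H(m)\,m\cdot(\partial_1m\times\partial_2m)+\operatorname{div}\Psi(m)+\gamma|\nabla m-J(m)|^2,
\]
with equality for $m=m_*$. Here $H$ is continuous, $|\Psi(n)|\lesssim|n-e_3|^2$ and $|d\Psi(n)|\lesssim|n-e_3|$. Almost everywhere on $\{m=\pm e_3\}$ we have $\nabla m=0$ and the density is $0$ or $2h$, so the bound persists after decreasing $\gamma$. The divergence has zero integral. The first term has integral $Q(m)\int_{\Sp}H$ in any degree \cite[Lemma 6.1]{Duan}, and the choice $m=m_*$ gives $\int_{\Sp}H=-E_*$. For $h\ge16/9$, an independent derivation is in \cite[Section 3]{Li}.

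From now on $h>h_c$, which covers all $h\ge1$. Given $N\ge0$ and $X=(x_1,\dots,x_N)\in(\R^2)^N$, we define
\[
S_X=e_3+\sum_{j=1}^N\big(m_*(\cdot-x_j)-e_3\big),\qquad r_{ij}=|x_i-x_j|,\qquad d(X)=\min_{i\ne j}r_{ij},
\]
\[
U(r)=2\pi b^2K_0(kr),\qquad W(X)=\sum_{i<j}U(r_{ij}).
\]
If $N\le1$, then $d=\infty$ and $W=0$.

\subsection{The Landau-Lifshitz-Gilbert flow}

Let $L=-\Delta+2\nabla\times{}+h$, so that $E(m)=\frac12\ps{Lu}{u}$ and the effective field is $-Lu$. Let $P_m$ be the orthogonal projection onto $m^\perp$. For a damping $\alpha>0$, the equation reads
\begin{equation}\label{llg}\tag{LLG}
\partial_tm=m\times\tau+\alpha\tau,\qquad\tau=\tau(m)=-P_mLu.
\end{equation}
A \emph{strong solution} on $[0,T)$ is a solution $m\in C([0,T),H^1_*)$ with $u\in L^2_\loc([0,T),H^2)$. For such a solution $\partial_tm\in L^2_\loc([0,T),L^2)$, the degree is constant, and
\begin{equation}\label{diss}
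\frac d{dt}\cE(m)=\ps{Lu}{\partial_tm}=-\alpha\|\tau\|_{L^2}^2.
\end{equation}

\begin{thm}\label{cauchy}
Strong solutions are determined by their initial data. There is $\delta_*>0$, depending only on $h$, such that each $m_0\in H^1_*$ with $\cE(m_0)\le\delta_*$ generates a global strong solution. This solution belongs to $C((0,\infty),H^2_*)$.
\end{thm}

This is proved in Appendix \ref{appB}.

\subsection{Main result: asymptotic stability of skyrmions}

Berthoumieu and C\^ote \cite[Theorem 1.4]{BC} proved the exponential asymptotic stability of one skyrmion, for $h\ge h_0$ and data in $H^2_*$. Their smallness condition involves a function of the $H^1$ and $H^2$ norms which controls the $L^\infty$ norm of the perturbation, and they left open the case where only the $H^1$ norm is small. We settle this case, and we treat any number of skyrmions under a single condition on the energy.

We identify $\R^2$ with $\mathbb C$. We call $\omega\in(\R^2)^N$ a \emph{critical packing} if $\min_{i\ne j}|\omega_i-\omega_j|=1$ and if there are numbers $\lambda_{ij}=\lambda_{ji}\ge0$, which vanish unless $|\omega_i-\omega_j|=1$, such that
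\begin{equation}\label{packing}
\omega_j=\sum_{i\ne j}\lambda_{ij}(\omega_j-\omega_i),\qquad1\le j\le N.
\end{equation}
These are the Kuhn-Tucker conditions for the penny-packing problem \cite{GS}, in which $\sum|\omega_j|^2$ is minimized over the centers of non-overlapping discs of diameter $1$.

\begin{thm}\label{main}
Assume $h>h_c$. There are positive constants $\delta_*,\lambda_*,C$, depending only on $h$, with the following property. Let $\alpha>0$, and let $m_0\in H^1_*$ satisfy
\[
\cE(m_0)=E(m_0)+E_*Q(m_0)\le\delta_*.
\]
Then $N=-Q(m_0)\ge0$, and there is $X\in C^1(\R_+,(\R^2)^N)$ such that the global solution with datum $m_0$ satisfies
\[
m(t)=S_{X(t)}+\eta(t),\qquad\|\eta(t)\|_{H^1}^2+W(X(t))\le C\cE(m_0).
\]

(i) If $N\le1$, there are $X_\infty$ and $C_*=C_*(h,\alpha)$ such that, for all $t>0$,
\[
\|\eta(t)\|_{H^1}+\min(1,\sqrt t)\|\eta(t)\|_{H^2}+|\dot X(t)|+|X(t)-X_\infty|\le C_*e^{-\alpha\lambda_*t}\cE(m_0)^{1/2}.
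\]

(ii) If $N\ge2$, then, as $t\to\infty$, the quantity $t\,\cE(m(t))$ stays between two positive constants, and
\[
\|\eta(t)\|_{H^2}=O\Big(\frac{\log t}t\Big),\qquad d(X(t))=\frac1{\sqrt h}\Big(\log t-\frac12\log\log t\Big)+O(1).
\]
Moreover there is a critical packing $\omega$ such that
\[
x_j(t)=\frac{\log t}{\sqrt h}\Big(e^{-\ri\beta\log\log t}\,\omega_j+o(1)\Big),\qquad\beta=\frac{8\pi}{\alpha\|\nabla m_*\|_{L^2}^2}.
\]
\end{thm}

\begin{cor}\label{single}
Assume $h>h_c$. There is $\delta>0$, depending only on $h$, such that for every $m_0\in H^1_*$ with $\|m_0-m_*\|_{H^1}\le\delta$, conclusion (i) holds with $N=1$ and with $\|m_0-m_*\|_{H^1}$ in place of $\cE(m_0)^{1/2}$. If in addition $m_0\in H^2_*$, then
\[
\|\eta(t)\|_{H^2}\le C_*e^{-\alpha\lambda_*t}\|m_0-m_*\|_{H^2}\qquad\text{for all }t\ge0.
\]
\end{cor}

Corollary \ref{single} contains the main theorem of \cite{BC}, and is the case $f_4(x,y)=x$ discussed after that theorem. More generally, Theorem \ref{main} applies as soon as $\|m_0-S_X\|_{H^1}^2+W(X)$ is small for some $X$, by Lemma \ref{degree} and \eqref{energy} below. It also shows that, whatever the degree, the only stationary solutions with $\cE\le\delta_*$ are $e_3$ and the translates of $m_*$. For $N=2$, a critical packing is a pair of opposite points. For $N=3$, it is an equilateral triangle or a straight chain.

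Our constant $\delta_*$ is not explicit. In particular, we do not know whether the conclusion extends up to the level $\cE=4\pi-E_*$, at which one skyrmion can be replaced by a concentrated harmonic map. Nor do we determine which critical packings occur.

The repulsion of skyrmions and their description by Thiele's equation \cite{Thiele} are well known at the formal and numerical level, see \cite{BSS,CGC,RSN}. We are not aware of an earlier rigorous description of the long-time dynamics of several skyrmions in the plane. Logarithmic distances also occur for the damped Klein-Gordon equation: see \cite{CMYZ} for two solitons, \cite{CMY} for dimension one, and \cite{Ish3,Ish4} for three and four solitons.

As in \cite{BC,CI}, we combine modulation and dissipation. We use no moving frame, and we rely on exact quadratic identities instead (Section \ref{secE}). In Section \ref{secC} we show that the dissipation controls $\eta$ in $H^2$ without any smallness in $L^\infty$, and we exclude bound states of distant skyrmions by a Pohozaev identity. All these estimates are uniform in $N$. In Section \ref{secP} we derive the equations of the centers. Their rescaled moment of inertia is almost monotone, and the \L ojasiewicz inequality then gives the limit shape.

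\begin{notations}
We write $\|\cdot\|$ for the $L^2$ norm, $\ps\cdot\cdot$ for the $L^2$ product or the duality of $H^{-1}$ and $H^1$, and $\|\eta\|_\ul=\sup_x\|\eta\|_{H^1(B(x,1))}$. A dot denotes the real scalar product. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ depend only on $h$, except in Section \ref{secP} and Appendix \ref{appB}.
\end{notations}

\section{Energy estimates}\label{secE}

\subsection{Expansion of the energy}

Let $u_*=m_*-e_3$. The Euler-Lagrange equation is $Lu_*=\Lambda_*m_*$, with $\Lambda_*=m_*\cdot Lu_*$. We set
\[
A_*=L-\Lambda_*,\qquad\rho(x)=\langle x\rangle^{-1/2}e^{-k|x|},\qquad\tilde\rho(x)=\langle x\rangle\rho(x).
\]
By Proposition \ref{static}(a) and \eqref{ode}, the functions $u_*$ and $\Lambda_*$ are $O(\rho)$, and $u_{*,3}=-|u_*|^2/2$ is $O(\rho^2)$. The same bounds hold for their derivatives.

Let $d=d(X)\ge1$. An index $j$ denotes translation by $x_j$, as in $m_j,u_j,\Lambda_j,\rho_j$. We put $q_{ij}=\rho(x_i-x_j)$ and $q=\max_{i\ne j}q_{ij}$, with $q=0$ if $N\le1$. Thus $W\simeq\sum_{i<j}q_{ij}$. The interactions are measured by
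\[
\Theta=\sum_{i\ne j}\rho_i\rho_j\le\tilde\Theta=\sum_{i\ne j}\tilde\rho_i\rho_j,\qquad\Xi=\sum_{i,j,n\text{ distinct}}\tilde\rho_i\rho_j\rho_n.
\]
Lemma \ref{sums} gives, uniformly in $N$,
\begin{equation}\label{small}
\|\tilde\Theta\|^2+\int\Xi+\sum_{i<j}q_{ij}^{5/4}\lesssim q^{1/4}W,\qquad\int\Theta\sum_j\tilde\rho_j\lesssim W.
\end{equation}
Finally, we write $S=S_X$ and
\[
\Lambda=\sum_j\Lambda_j,\qquad A=L-\Lambda,\qquad\cR=\sum_{i\ne j}\Lambda_ju_i,\qquad p=\sum_{i<j}u_i\cdot u_j.
\]
The functions $S$ and $\Lambda$ are bounded, while $\cR$ and $p$ are $O(\Theta)$. Again the same holds for their derivatives.

\begin{lem}\label{expansion}
Let $m=S+\eta\in H^1_*$. Then
\begin{gather}
S\cdot\eta=-p-\tfrac12|\eta|^2,\qquad m\cdot\eta=-p+\tfrac12|\eta|^2,\label{constraint}\\
E(m)-NE_*=\cW(X)-\ps\cR\eta+\tfrac12\ps{A\eta}\eta,\label{energy}
\end{gather}
where $\cW(X)=\sum_{i<j}\ps{Lu_j}{u_i}-\int\Lambda p$. If $m\in H^2_*$, then
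\begin{equation}\label{tension}
\tau(m)=-P_m(A\eta-\cR).
\end{equation}
\end{lem}

\begin{proof}
Since $2u_{j,3}+|u_j|^2=0$, we have $|S|^2=1+2p$, which gives \eqref{constraint}. Next, $L(S-e_3)=\sum\Lambda_jm_j=\Lambda S-\cR$. Hence $Lu=\Lambda m+A\eta-\cR$, and \eqref{tension} follows. Expanding the quadratic form $E$, we find
\[
E(m)=NE_*+\sum_{i<j}\ps{Lu_j}{u_i}+\ps{\Lambda S-\cR}\eta+\tfrac12\ps{L\eta}\eta.
\]
Inserting \eqref{constraint} gives \eqref{energy}.
\end{proof}

\subsection{Interaction term}

Define
\[
w(y)=\int_{\R^2}\Lambda_*(x-y)\,u_{*,3}(x)-\Lambda_*(x)\,u_*(x)\cdot u_*(x-y)\,dx.
\]
Using $Lu_j=\Lambda_j(e_3+u_j)$, we obtain
\begin{gather}
\cW(X)=\sum_{i<j}\Big(w(x_j-x_i)-\sum_{n\ne i,j}\int\Lambda_n\,u_i\cdot u_j\Big),\label{Wpair}\\
\partial_lw(x_j-x_i)=\int-\partial_l\Lambda_j\,u_{i,3}+\Lambda_i\,u_i\cdot\partial_lu_j.\label{gradw}
\end{gather}

\begin{lem}\label{pair}
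For $|y|\ge1$, the function $w(y)-U(|y|)$ and its gradient are $O(e^{-3k|y|/2})$. Consequently,
\[
|\cW-W|\lesssim q^{1/4}W,\qquad|\nabla_{x_j}\cW|\lesssim W.
\]
\end{lem}

\begin{proof}
We write $\approx$ for equality up to a term of the stated size. Let $v=\sin\theta\,e_\psi$ be the horizontal part of $u_*$, and $\curl v=\partial_1v_2-\partial_2v_1$. The Euler-Lagrange equation gives $\Lambda_*=2\curl v+O(\rho^2)$ and
\[
(h-\Delta)v=\Lambda_*v-2(\partial_2u_{*,3},-\partial_1u_{*,3})=O(\rho^2).
\]
Since $\rho^2*\rho^2=O(e^{-7k|y|/4})$, an integration by parts yields
\[
w(y)\approx\int2\curl v(\cdot-y)\,u_{*,3}-\Lambda_*\,v\cdot v(\cdot-y)=-\int v(\cdot-y)\cdot(h-\Delta)v.
\]
We have $v=(-\partial_2\varphi,\partial_1\varphi)$ with $\varphi=-\int_{|x|}^\infty\sin\theta\,dr$. The function $g=(h-\Delta)\varphi$ is radial, tends to $0$ at infinity and has gradient $O(\rho^2)$, so $g=O(\rho^2)$. Let $G=\frac1{2\pi}K_0(k|\cdot|)$, so that $\varphi=G*g$. Then
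\[
w\approx g*\Delta\varphi=h\,G*g*g-g*g\approx h\,G*(g*g).
\]
For a radial function $f=O(e^{-7k|x|/4})$, the radial Green formula gives
\[
2\pi\,G*f(y)=K_0(k|y|)\int_{|x|<|y|}fI_0(k|x|)+I_0(k|y|)\int_{|x|>|y|}fK_0(k|x|)\approx\hat fK_0(k|y|),
\]
where $\hat f=\int fI_0(k|x|)\,dx=\int fe^{kx_1}dx$. We apply this first to $f=g$. As $\varphi\sim-\frac bkK_0(k|x|)$, we get $\hat g=-2\pi b/k$. We then apply it to $f=g*g$, for which $\hat f=\hat g^2$. This gives $w\approx2\pi b^2K_0(k|y|)$. The last two bounds follow from \eqref{Wpair} and \eqref{small}.
\end{proof}

\subsection{The force on a skyrmion}

Let $F=(F_1,\dots,F_N)=-\nabla W$, that is
\[
F_j=\sum_{i\ne j}|U'(r_{ij})|\,\frac{x_j-x_i}{r_{ij}}.
\]

\begin{lem}\label{force}
If $m=S+\eta\in H^2_*$, then for all $j$ and $l=1,2$,
\[
\big|\ps{\tau(m)}{\partial_lm_j}+F_{j,l}\big|\lesssim\|\eta\|_{H^2}^2+q^{1/4}W.
\]
Moreover $q\lesssim\sum_j|F_j|\lesssim W$.
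\end{lem}

\begin{proof}
Put $Z=\partial_lm_j$, $z=\sum_{i\ne j}u_i$ and $\xi=m-m_j=z+\eta$. By \eqref{tension} for one skyrmion, $\tau=-P_m(L-\Lambda_j)\xi$. We also have
\[
(L-\Lambda_j)Z=(\partial_l\Lambda_j)m_j,\qquad m_j\cdot\xi=-\tfrac12|\xi|^2,\qquad m\cdot Z=\xi\cdot Z.
\]
Therefore
\[
\ps\tau Z=\frac12\int\partial_l\Lambda_j|\xi|^2+\int(\xi\cdot Z)\,m\cdot(L-\Lambda_j)\xi.
\]
The terms in which at least one $\xi$ is replaced by $\eta$ are $O(\|\eta\|_{H^2}^2+\|\Theta\|^2)$. In the remaining terms we use $Lz=\sum_{i\ne j}\Lambda_im_i$. The term containing $\Lambda_jz$ is $O(\|\Theta\|^2)$, and the products of three different skyrmions are $O(\int\Xi)$. Replacing $m\cdot m_i$ by $1$ in $\sum_{i\ne j}\int(u_i\cdot Z)\Lambda_i\,m\cdot m_i$ costs $O(\int\Theta|\eta|+\Theta^2)$. What is left is
\[
\sum_{i\ne j}\int\tfrac12\partial_l\Lambda_j|u_i|^2+\Lambda_i\,u_i\cdot Z=\sum_{i\ne j}\partial_lw(x_j-x_i),
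\]
by \eqref{gradw}. The first claim follows from Lemma \ref{pair} and \eqref{small}.

The upper bound on $F$ is clear. For the lower bound, label the points so that $r_{12}=d$. Let $e=(x_2-x_1)/d$ and $\mathcal I=\{j:x_j\cdot e\ge x_2\cdot e\}$. The internal forces cancel, so
\[
\sum_{j\in\mathcal I}F_j\cdot e=\sum_{j\in\mathcal I,\ i\notin\mathcal I}|U'(r_{ij})|\frac{(x_j-x_i)\cdot e}{r_{ij}}\ge|U'(d)|\gtrsim q.\qedhere
\]
\end{proof}

\section{Control of the perturbation \texorpdfstring{$\eta$}{eta}}\label{secC}

\subsection{Spectral property of the linearized operator}

The orthogonality conditions adapted to \eqref{llg} involve the tangent fields
\[
Y^l=\frac{\alpha\,\partial_lm_*+m_*\times\partial_lm_*}{\sqrt{1+\alpha^2}},\qquad l=1,2.
\]
We write $\ps\eta Y=(\ps\eta{Y^1},\ps\eta{Y^2})\in\R^2$ and $\mathcal D=\frac12\|\nabla m_*\|^2$. By symmetry, and since $Q(m_*)=-1$,
\begin{equation}\label{matrix}
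\ps{\xi\cdot\nabla m_*}Y=M\xi\quad\text{for }\xi\in\R^2=\mathbb C,\qquad M=\frac{\alpha\mathcal D+4\pi\ri}{\sqrt{1+\alpha^2}}.
\end{equation}
Note that $|M|\ge\min(\mathcal D,4\pi)$. This is why the constants of this section are independent of $\alpha$.

\begin{lem}\label{spectral}
There are $c,C>0$ such that, for all $\eta\in H^1(\R^2,\R^3)$,
\begin{align}
c\|\eta\|_{H^1}^2&\le\ps{A_*\eta}\eta+C\|m_*\cdot\eta\|^2+C|\ps\eta Y|^2,\label{coer1}\\
c\|\eta\|_{H^1}^2&\le\ps{L\eta}\eta+C\|e_3\cdot\eta\|^2.\label{coer0}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{coer0} follows from
\begin{equation}\label{Lform}
\ps{L\eta}\eta=\|\nabla\eta\|^2+h\|\eta\|^2+4\int\eta_3(\partial_1\eta_2-\partial_2\eta_1).
\end{equation}
We next consider tangent fields, following the strategy of \cite[Corollary 1.2]{Li}. Such a field can be written $\phi=\zeta\cdot\nabla m_*$. Assume first that $\zeta\in C_c^\infty$, and let $m_s(x)=m_*(x+s\zeta(x))$. Then
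\[
\cE(m_s)=\tfrac12\ps{A_*(m_s-m_*)}{m_s-m_*},\qquad\nabla m_s-J(m_s)=s\,\nabla m_*(x+s\zeta)\nabla\zeta.
\]
Letting $s\to0$ in \eqref{calib} gives $\ps{A_*\phi}\phi\ge2\gamma\|\nabla m_*\nabla\zeta\|^2$. By density and Fatou's lemma, this holds for all tangent $\phi\in H^1$. Hence the form is non-negative, and it vanishes only if $\zeta$ is constant.

Suppose that tangent fields $\phi_n$ satisfy $\|\phi_n\|_{H^1}=1$, $\ps{\phi_n}{\partial_lm_*}=0$ and $\ps{A_*\phi_n}{\phi_n}\to0$. We may assume that $\phi_n\rightharpoonup\phi$. As $\phi_{n,3}=-u_*\cdot\phi_n$ converges strongly in $L^2$, the last term of \eqref{Lform} passes to the limit, and so does $\int\Lambda_*|\phi_n|^2$. Thus $\ps{A_*\phi}\phi\le0$, which forces $\phi=0$. But then $\liminf\ps{A_*\phi_n}{\phi_n}\ge\min(1,h)$, a contradiction. So the form is coercive on tangent fields orthogonal to $\partial_1m_*,\partial_2m_*$.

For a general tangent field, write $\phi=\phi^\perp+\xi\cdot\nabla m_*$ with $\phi^\perp$ orthogonal to $\partial_1m_*,\partial_2m_*$. The form takes the same value at $\phi$ and $\phi^\perp$, since $A_*\partial_lm_*$ is normal. Moreover $|\xi|\lesssim|\ps\phi Y|+\|\phi^\perp\|$ by \eqref{matrix}. This proves \eqref{coer1} for tangent fields.

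Finally, let $\eta=\phi+\mu m_*$ with $\mu=m_*\cdot\eta$. The term $(\Delta\mu)m_*$ is pointwise orthogonal to $\phi$. Integrating by parts the first order terms, we get
\[
\ps{A_*\eta}\eta=\ps{A_*\phi}\phi+\|\nabla\mu\|^2+O\big(\|\mu\|\,\|\phi\|_{H^1}+\|\mu\|^2\big).
\]
Since $\ps\eta Y=\ps\phi Y$, Young's inequality gives \eqref{coer1}.
\end{proof}

\subsection{Orthogonal decomposition of the magnetization}

We say that $m=S_X+\eta\in H^1_*$ is an \emph{$\eps$-decomposition} if
\[
d(X)\ge1/\eps,\qquad\|\eta\|_\ul\le\eps,\qquad\ps\eta{Y_j}=0\quad\text{for }1\le j\le N.
\]
The smallness is only required locally, so that $\eps$ can be chosen independently of $N$. Summing the Sobolev and Ladyzhenskaya inequalities over unit balls gives
\begin{equation}\label{lady}
\|\eta\|_{L^4}^2\lesssim\|\eta\|_\ul\|\eta\|_{H^1},\qquad\|\nabla\eta\|_{L^4}^2\lesssim\|\eta\|_\ul\|\eta\|_{H^2}.
\end{equation}
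In the rest of this section, $\eps_0>0$ is a small constant depending only on $h$, which we decrease finitely many times.

\begin{lem}\label{degree}
If $m\in H^1_*$, $d(X)\ge1/\eps_0$ and $\|m-S_X\|_\ul\le\eps_0$, then $Q(m)=-N$.
\end{lem}

\begin{proof}
We argue as in \cite{BN,SU}. Let $m^s$ be the mollification of $m$ at scale $s\le s_0=\sqrt{\eps_0}$. By the Poincar\'e inequality,
\[
\big|1-|m^s(x)|\big|\lesssim\|\nabla m\|_{L^2(B(x,s))}\lesssim s_0.
\]
Moreover $|m^{s_0}-S_X|\lesssim s_0+\eps_0/s_0$. So $m$ is connected to $S_X/|S_X|$ in $H^1_*$, first through the maps $m^s/|m^s|$ and then through a normalized segment. Replacing $X$ by $\lambda X$ and letting $\lambda\to\infty$ shows that $S_X/|S_X|$ has degree $-N$.
\end{proof}

\begin{lem}\label{coercive}
Every $\eps_0$-decomposition satisfies
\begin{gather}
\ps{A\eta}\eta\ge c\|\eta\|_{H^1}^2-C\|\Theta\|^2,\label{coerN}\\
\cE(m)\simeq\|\eta\|_{H^1}^2+W(X).\label{equiv}
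\end{gather}
\end{lem}

\begin{proof}
Let $R=1/\eps_0$. We choose $\chi_0,\dots,\chi_N$ with values in $[0,1]$ such that $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\lesssim R^{-2}$. For $j\ge1$, we require that $\chi_j$ equal $1$ on $B(x_j,R/4)$ and be supported in $B(x_j,R/3)$. Since $\eta\cdot(\nabla\chi_j\times\eta)=0$,
\[
\ps{A\eta}\eta=\sum_{j=0}^N\ps{A(\chi_j\eta)}{\chi_j\eta}+O(R^{-2})\|\eta\|^2.
\]
By Lemma \ref{sums}(a), up to errors $O(e^{-kR/8})$, the pair $(\Lambda,S)$ equals $(\Lambda_j,m_j)$ on the support of $\chi_j$ for $j\ge1$, and equals $(0,e_3)$ on the support of $\chi_0$. By orthogonality and the Cauchy-Schwarz inequality,
\[
\sum_{j\ge1}|\ps{\chi_j\eta}{Y_j}|^2\lesssim\int\sum_{j\ge1}(1-\chi_j)\rho_j|\eta|^2\lesssim e^{-kR/8}\|\eta\|^2.
\]
We apply \eqref{coer0} to $\chi_0\eta$ and the translates of \eqref{coer1} to the other pieces. For large $R$, this gives $\ps{A\eta}\eta\ge c\|\eta\|_{H^1}^2-C\|S\cdot\eta\|^2$. By \eqref{constraint} and \eqref{lady}, $\|S\cdot\eta\|\lesssim\|\Theta\|+\eps_0\|\eta\|_{H^1}$, and \eqref{coerN} follows.

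By Lemma \ref{degree}, $\cE(m)=E(m)-NE_*$. We obtain \eqref{equiv} from \eqref{energy}, \eqref{coerN}, Lemma \ref{pair} and the bound $\|\Theta\|^2\lesssim q^{1/4}W$.
\end{proof}

\begin{prop}\label{decomp}
For each $\eps\in(0,\eps_0]$ there is $\delta>0$, depending only on $\eps$ and $h$, such that every $m\in H^1_*$ with $\cE(m)\le\delta$ has an $\eps$-decomposition.
\end{prop}

\begin{proof}
\emph{Step 1: local structure.} Let $R\ge4$ and $\eps'>0$. We claim that, for small $\delta$ and every $x_0$, the map $m$ is $\eps'$-close in $H^1(B(x_0,3R))$ either to $e_3$ or to a translate of $m_*$.

Indeed, let $\cE(m_n)\to0$ and, after translations, $x_0=0$. Since $J$ is continuous on $\Sp$, \eqref{calib} shows that a subsequence converges in $H^1_\loc$ to a solution $m$ of $\nabla m=J(m)$. This map is $C^1$. As in \cite[Section 3]{Li}, on a component of $\{m\ne e_3\}$ we have $\nabla(m_*^{-1}\circ m)=I$, so that $m=m_*(\cdot-a)$ there. Since $m_*$ omits the value $e_3$, this component has no boundary. This proves the claim.

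\emph{Step 2: the centers.} Call $a$ a center if $\|m-m_*(\cdot-a)\|_{H^1(B(a,2R))}\le\eps'$. For small $\eps'$, two centers at distance at most $R$ are at distance at most $1$, because $m_*$ is injective. Let $X^0$ be a maximal family of centers with mutual distances larger than $R$. It is finite since $u\in L^2$. We estimate $m-S_{X^0}$ in $H^1(B(x_0,1))$, using Lemma \ref{sums}(a) for the tails.

If $x_0$ is within $R/2$ of a point of $X^0$, this norm is $O(\eps'+e^{-kR/8})$ by the definition of a center. Otherwise we apply Step 1 at $x_0$. If it provides a translate $m_*(\cdot-a)$, then $|a-x_0|>R/4$: if not, $a$ would be a center, hence within distance $1$ of $X^0$. So both $m$ and $S_{X^0}$ are close to $e_3$ on $B(x_0,1)$. In all cases,
\[
\|m-S_{X^0}\|_\ul\lesssim\eps'+e^{-kR/8}.
\]

\emph{Step 3: modulation.} Let $\Omega_j(X)=\ps{m-S_X}{Y_j}$. We have $|\Omega_j(X^0)|\lesssim\|m-S_{X^0}\|_\ul$. By \eqref{matrix} and Lemma \ref{sums}(b),
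\begin{equation}\label{jacobian}
d\Omega_j(X)\xi=M\xi_j+O\big(\|m-S_X\|_\ul+q^{1/4}\big)\max_i|\xi_i|.
\end{equation}
Moreover $\|S_X-S_{X^0}\|_\ul\lesssim\max_j|x_j-x_j^0|$ if this maximum is at most $1$. Hence $X\mapsto X-M^{-1}\Omega(X)$ is a contraction, for the maximum norm, on a ball centered at $X^0$ of radius $C(\eps'+e^{-kR/8})$. Its fixed point gives an $\eps$-decomposition if we choose $R$ large, then $\eps'$ small, and then $\delta$ small.
\end{proof}

\subsection{Second order estimate}

\begin{lem}\label{elliptic}
If $m\in H^2_*$, every $\eps_0$-decomposition of $m$ satisfies
\[
\|\eta\|_{H^2}\lesssim\|\tau(m)\|+\|\Theta\|.
\]
\end{lem}

\begin{proof}
By \eqref{tension}, $P_m\Delta\eta=\tau+O(|\nabla\eta|+|\eta|+\Theta)$. The identities $|m|^2=1$ and $|S|^2=1+2p$ give the normal component:
\[
m\cdot\Delta\eta=-2\nabla S:\nabla\eta-|\nabla\eta|^2-\eta\cdot\Delta S-\Delta p.
\]
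By \eqref{lady}, the term $|\nabla\eta|^2$ can be absorbed, so that
\begin{equation}\label{H2H1}
\|\eta\|_{H^2}\lesssim\|\tau\|+\|\Theta\|+\|\eta\|_{H^1}.
\end{equation}
Using \eqref{tension} again, we write
\[
\ps{A\eta}\eta=\ps{\cR-\tau}\eta+\int\big(m\cdot(A\eta-\cR)\big)(m\cdot\eta).
\]
By \eqref{constraint} and \eqref{lady}, $\|m\cdot\eta\|\lesssim\|\Theta\|+\eps_0\|\eta\|_{H^1}$. Put $\kappa=\|\tau\|+\|\Theta\|$. Then \eqref{coerN} and \eqref{H2H1} give
\[
\|\eta\|_{H^1}^2\lesssim\kappa^2+\kappa\|\eta\|_{H^1}+\eps_0\|\eta\|_{H^1}^2.
\]
Hence $\|\eta\|_{H^1}\lesssim\kappa$, and we conclude by \eqref{H2H1}.
\end{proof}

\subsection{Absence of bound states}

Lemma \ref{force} excludes stationary configurations only when $d$ is large in terms of $N$. The next result removes this dependence.

\begin{prop}\label{liouville}
A map $m\in H^2_*$ with $\tau(m)=0$ has no $\eps_0$-decomposition with $N\ge2$.
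\end{prop}

\begin{proof}
Suppose that it has one. By Lemma \ref{elliptic} and \eqref{small},
\begin{equation}\label{etastat}
\|\eta\|_{H^2}^2+\|\tilde\Theta\|^2\lesssim W.
\end{equation}
Let $B=2\nabla\times{}+2h$. We test the equation with $\chi(x/R)\,x\cdot\nabla m$, where $\chi$ is a cut-off, and let $R\to\infty$. This gives the Pohozaev identity $\ps{Bu}u=0$. In the same way $\ps{Bu_j}{u_j}=0$. Therefore
\begin{equation}\label{poho}
0=\sum_{i\ne j}\ps{Bu_j}{u_i}+2\sum_j\ps{Bu_j}\eta+O(W).
\end{equation}
Set $\Sigma=x\cdot\nabla m_*$ and $\Gamma=x\cdot\nabla\Lambda_*+2\Lambda_*$. Both are $O(\tilde\rho)$, and $\Sigma_3=O(\tilde\rho\rho)$. Applying $x\cdot\nabla$ to $Lu_*=\Lambda_*m_*$ and translating, we find
\begin{equation}\label{scaling}
Bu_j=\Gamma_jm_j-(L-\Lambda_j)\Sigma_j.
\end{equation}

\emph{The second sum in \eqref{poho} is $O(W)$.} By \eqref{scaling},
\[
\ps{Bu_j}\eta=\int\Gamma_j\,m_j\cdot\eta-\sum_{i\ne j}\int\Lambda_i\,\Sigma_j\cdot\eta-\ps{\Sigma_j}{A\eta}.
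\]
By \eqref{constraint}, $|m_j\cdot\eta|\lesssim\Theta+|\eta|^2+|\eta|\sum_{i\ne j}\rho_i$. Since $\tau=0$, we have $A\eta=\cR+(m\cdot(A\eta-\cR))m$. Finally $\Sigma_j\cdot m=\Sigma_j\cdot(m-m_j)$, so that $\sum_j|\Sigma_j\cdot m|\lesssim|\eta|+\tilde\Theta$. Altogether,
\[
\sum_j|\ps{Bu_j}\eta|\lesssim\int\Theta\sum_j\tilde\rho_j+(\|\eta\|+\|\tilde\Theta\|)(\|\eta\|_{H^2}+\|\Theta\|)\lesssim W,
\]
by \eqref{small} and \eqref{etastat}.

\emph{The first sum in \eqref{poho} is negative and much larger.} By \eqref{scaling} and $Lu_i=\Lambda_im_i$,
\[
\ps{Bu_j}{u_i}=\int\Gamma_j\,m_j\cdot u_i-\Lambda_i\,m_i\cdot\Sigma_j+\Lambda_j\,\Sigma_j\cdot u_i.
\]
By Lemma \ref{sums}(b), every term bounded by $\tilde\rho_j\rho_j\rho_i$ or by $\tilde\rho_i\rho_i\rho_j$ contributes $O(q_{ij})$. Discarding such terms leaves
\[
\sum_{l=1,2}\int(x-x_j)_l\,\big(\partial_l\Lambda_j\,u_{i,3}-\Lambda_i\,u_i\cdot\partial_lu_j\big).
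\]
For the same reason, we may replace $x-x_j$ by $x_i-x_j$. By \eqref{gradw} and Lemma \ref{pair},
\[
\ps{Bu_j}{u_i}=(x_j-x_i)\cdot\nabla w(x_j-x_i)+O(q_{ij})=r_{ij}U'(r_{ij})+O(q_{ij}).
\]
As $U'\le-kU$, \eqref{poho} yields $0\le(C-2kd)W$. This is impossible if $\eps_0$ is small, because $d\ge1/\eps_0$ and $W>0$.
\end{proof}

We now fix $\eps_0$, small enough also for the matrix in \eqref{jacobian} to be uniformly invertible at any $\eps_0$-decomposition. By Proposition \ref{decomp} and \eqref{equiv}, there is $\delta_*=\delta_*(h)\in(0,1)$ with the following property:
\begin{equation}\label{choice}
\parbox{0.82\textwidth}{if $\cE(m)\le2\delta_*$, then $m$ has an $\eps_0$-decomposition, and each of its $\eps_0$-decompositions is an $\frac{\eps_0}2$-decomposition.}
\end{equation}

\section{Proof of the main results}\label{secP}

Let $\cE(m_0)\le\delta_*$, and let $m$ be the solution given by Theorem \ref{cauchy}. By \eqref{choice} and Lemma \ref{degree}, $N=-Q(m_0)\ge0$. Constants may now depend on $\alpha$ and $N$, but the ones in \eqref{equiv} and Lemma \ref{elliptic} still depend only on $h$. Appendix \ref{appB} also shows that
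\begin{equation}\label{smoothing}
\|\tau(t)\|\lesssim\|\tau(s)\|\qquad\text{for }0<s\le t\le s+1,
\end{equation}
where $s=0$ is allowed if $m_0\in H^2_*$.

\subsection{Dynamical modulation}

For a Schwartz field $Z$, \eqref{tension} gives
\begin{equation}\label{weak}
\ps{\partial_tm}Z=-\ps{A\eta-\cR}{\alpha P_mZ+Z\times m}.
\end{equation}
The right-hand side depends continuously on $m\in H^1_*$. Hence $(t,X)\mapsto\ps{m(t)-S_X}{Y_j}$ is of class $C^1$ for $t\ge0$. By \eqref{jacobian} and the implicit function theorem, an $\eps_0$-decomposition of $m_0$ continues as a $C^1$ curve $X(t)$. By \eqref{diss} and \eqref{choice}, this curve keeps providing $\eps_0$-decompositions. Differentiating the orthogonality conditions, we get
\begin{equation}\label{mod}
M\dot x_j=-\ps{\partial_tm}{Y_j}+O\big(\|\eta\|_\ul+q^{1/4}\big)\max_i|\dot x_i|.
\end{equation}
Together with \eqref{llg} and \eqref{weak}, this implies
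\begin{equation}\label{speed}
|\dot X|\lesssim\|\tau\|,\qquad|\dot X|\lesssim\|\eta\|_{H^1}+\|\Theta\|.
\end{equation}
In particular $\dot X$ is bounded, so the curve is global. The first estimate of Theorem \ref{main} follows from \eqref{equiv} and \eqref{diss}.

\subsection{The case of at most one skyrmion}

Here $\Theta=0$ and $W=0$. By \eqref{equiv} and Lemma \ref{elliptic}, there is $\lambda_*=\lambda_*(h)>0$ such that $\|\tau\|^2\ge2\lambda_*\cE(m)$. By \eqref{diss},
\[
\cE(m(t))\le e^{-2\alpha\lambda_*t}\cE(m_0).
\]
With \eqref{equiv} and \eqref{speed}, this gives the bounds on $\|\eta\|_{H^1}$, $\dot X$ and $X-X_\infty$. Let $t'=\max(0,t-1)$. By Lemma \ref{elliptic} and \eqref{smoothing},
\[
\min(1,t)\|\eta(t)\|_{H^2}^2\lesssim\int_{t'}^t\|\tau\|^2\le\frac1\alpha\cE(m(t')).
\]
This proves Theorem \ref{main}(i).

\begin{proof}[Proof of Corollary \ref{single}]
For small $\delta$ we have $Q(m_0)=-1$, and \eqref{energy} gives $\cE(m_0)\le C(h)\|m_0-m_*\|_{H^1}^2$. So Theorem \ref{main}(i) applies. If $m_0\in H^2_*$, then $\|\tau(0)\|\lesssim\|m_0-m_*\|_{H^2}$ by \eqref{tension}. The last estimate follows from Lemma \ref{elliptic} and \eqref{smoothing} for $t\le1$, and from (i) for $t\ge1$.
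\end{proof}

\subsection{Separation of several skyrmions}

Let $N\ge2$. From here on $t$ is large and constants may depend on the solution. In particular $q\simeq W\simeq|F|$, by Lemma \ref{force}. We write $\cE=\cE(m(t))$. By \eqref{equiv}, Lemma \ref{elliptic} and \eqref{small},
\begin{equation}\label{basic}
\|\eta\|_{H^2}^2\lesssim\|\tau\|^2+W^{5/4},\qquad W\lesssim\cE\lesssim\|\tau\|^2+W.
\end{equation}

\emph{Step 1: $\cE\to0$.} By \eqref{diss}, there are times $t_n\to\infty$ with $\|\tau(t_n)\|\to0$. If the limit of $\cE$ were positive, then $d(X(t_n))$ would be bounded, by \eqref{basic}. We translate one point of a closest pair to the origin and pass to a subsequence. Then $N'\ge2$ of the centers converge to a configuration $X'$, the other ones tend to infinity, and $\eta(t_n)$ converges weakly in $H^2$ to some $\eta'$. The map $S_{X'}+\eta'$ lies in $H^2_*$ and is stationary, and the conditions defining an $\eps_0$-decomposition pass to the limit. This contradicts Proposition \ref{liouville}.

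\emph{Step 2: $\cE\lesssim1/t$.} By Lemma \ref{force} and \eqref{basic},
\[
W\lesssim|F|\lesssim\|\tau\|+\|\tau\|^2+W^{5/4}.
\]
The last term can be absorbed, since $W\to0$. Hence $\cE\lesssim\|\tau\|+\|\tau\|^2$. As $\cE\le1$, this means $\cE\lesssim\|\tau\|$. So $\dot\cE\le-c\cE^2$, and $W\lesssim\cE\lesssim1/t$. By Lemma \ref{sums}(d), $\|\Theta\|\lesssim dq\lesssim t^{-1}\log t$.

\emph{Step 3: decay of $\eta$.} Let $\zeta=\cE-\cW(X)$. By \eqref{energy}, \eqref{coerN} and Lemma \ref{elliptic},
\[
-C\|\Theta\|^2\le\zeta\le C\big(\|\tau\|^2+\|\Theta\|^2\big).
\]
By \eqref{diss}, Lemma \ref{pair} and \eqref{speed},
\[
\dot\zeta\le-\alpha\|\tau\|^2+CW\|\tau\|\le-\frac\alpha2\|\tau\|^2+Ct^{-2}.
\]
Thus $\dot\zeta+c\zeta\le Ct^{-2}\log^2t$, and so $|\zeta|\lesssim t^{-2}\log^2t$. Integrating the previous inequality gives $\int_{t-1}^t\|\tau\|^2\lesssim t^{-2}\log^2t$. By \eqref{smoothing}, Lemma \ref{elliptic} and \eqref{speed}, we conclude that
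\begin{equation}\label{decay}
\|\tau\|+\|\eta\|_{H^2}+|\dot X|\lesssim t^{-1}\log t.
\end{equation}

\emph{Step 4: Thiele's equation.} For any $Z\in\R^3$ we have
\[
\partial_tm\cdot(\alpha Z+m\times Z)=(1+\alpha^2)\,\tau\cdot Z.
\]
We take $Z=\partial_lm_j$ and use $\|\rho_j(m-m_j)\|\lesssim\|\eta\|+\|\Theta\|$. This gives
\[
\ps{\partial_tm}{Y_j^l}=\sqrt{1+\alpha^2}\,\ps\tau{\partial_lm_j}+O(t^{-2}\log^2t).
\]
By \eqref{mod}, \eqref{decay} and Lemma \ref{force}, we obtain $(\alpha\mathcal D+4\pi\ri)\dot x_j=(1+\alpha^2)F_j+O(t^{-6/5})$. Since $\beta=4\pi/(\alpha\mathcal D)$, this reads
\begin{equation}\label{thiele}
\dot X=a(1-\ri\beta)F+O(t^{-6/5}),\qquad a=\frac{(1+\alpha^2)\alpha\mathcal D}{\alpha^2\mathcal D^2+16\pi^2}>0.
\end{equation}
In particular $|\dot W|=|F\cdot\dot X|\lesssim W^2+t^{-6/5}W$. Gronwall's lemma applied to $1/W$ gives $1/W\lesssim t$. Therefore
\begin{equation}\label{size}
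\cE\simeq W\simeq|F|\simeq d^{-1/2}e^{-kd}\simeq1/t.
\end{equation}
This yields the stated asymptotics of $\cE$ and of $d$.

\subsection{The limit shape}

Let $\ell=-k^{-1}\log W$. By \eqref{size} and \eqref{thiele},
\begin{equation}\label{ell}
\ell=\frac{\log t}k+O(1),\qquad d=\ell+O(\log\ell),\qquad\dot\ell=\frac{a|F|^2}{kW}\big(1+O(t^{-1/5})\big)\simeq\frac1t.
\end{equation}
We use $\sigma=\log\ell$ as a new time, with derivative denoted by a prime, and we put $\nu=\sigma e^{-\sigma}$. Define
\[
y=\ell^{-1+\ri\beta}X,\qquad f=\ell^{\ri\beta}aF/\dot\ell.
\]
Both are bounded, since $|\dot X|\lesssim1/t$. Equation \eqref{thiele} becomes
\begin{equation}\label{yeq}
y'=(1-\ri\beta)(f-y)+O(\nu).
\end{equation}
Moreover
\[
f_j=\sum_{i\ne j}\lambda_{ij}(y_j-y_i),\qquad0\le\lambda_{ij}=\frac{a\ell\,|U'(r_{ij})|}{\dot\ell\,r_{ij}}\lesssim e^{-k(r_{ij}-d)}.
\]
Since $|y_i-y_j|-1=(r_{ij}-d)/\ell+O(\nu)$, it follows that
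\begin{equation}\label{contact}
\min_{i\ne j}|y_i-y_j|=1+O(\nu),\qquad\sqrt{\lambda_{ij}}\,\big||y_i-y_j|^2-1\big|\lesssim\nu.
\end{equation}

\emph{The moment of inertia.} We have $|U'(r)|=kU(r)(1+O(1/r))$ and $U(r_{ij})\lesssim We^{-k(r_{ij}-d)}$. Hence
\[
F\cdot X=\sum_{i<j}r_{ij}|U'(r_{ij})|=kW(d+O(1))=kW\ell\,(1+O(\nu)).
\]
Together with \eqref{ell}, this shows that $f\cdot y$ and $|f|^2$ are both equal to $akW/\dot\ell+O(\nu)$. So $f\cdot(f-y)=O(\nu)$. Also $y\cdot\ri f=0$, because $\lambda_{ij}$ is symmetric. Therefore \eqref{yeq} gives
\begin{equation}\label{inertia}
\tfrac12(|y|^2)'=y\cdot(f-y)+O(\nu)=-|f-y|^2+O(\nu).
\end{equation}
As $\nu$ is integrable, $|y|^2$ has a limit $I$. Set
\[
\Phi=|y|^2-I+e^{-\sigma/2},\qquad\Upsilon=|f-y|+e^{-\sigma/4}.
\]
For large $\sigma$, \eqref{inertia} gives $-\Phi'\gtrsim\Upsilon^2$. Since $\Phi\to0$, we have $\Phi>0$.

\emph{Convergence.} Consider the polynomial
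\[
\Pi(y,\mu)=|y|^2-\sum_{i<j}\mu_{ij}^2\big(|y_i-y_j|^2-1\big),
\]
and evaluate it along the bounded curve $(y,\mu)$ with $\mu_{ij}=\sqrt{\lambda_{ij}}$. By \eqref{contact},
\[
\Pi=|y|^2+O(\nu),\qquad\nabla_y\Pi=2(y-f),\qquad\nabla_\mu\Pi=O(\nu).
\]
The \L ojasiewicz inequality \cite{Loj} states that, given a compact set, there is $\vartheta\in[\frac12,1)$ such that $|\Pi-I|^\vartheta\lesssim|\nabla\Pi|$ at the points of this set where $|\Pi-I|$ is small enough. Thus, for large $\sigma$,
\[
\Phi^\vartheta\lesssim|\Pi-I|^\vartheta+e^{-\sigma/4}\lesssim\Upsilon,\qquad\text{and so}\qquad-(\Phi^{1-\vartheta})'\gtrsim\Upsilon\gtrsim|y'|.
\]
It follows that $\Upsilon$ and $|y'|$ are integrable, and that $y$ has a limit $y_\infty$. Choose a sequence of times along which $f-y\to0$ and the $\lambda_{ij}$ converge. By \eqref{contact}, the limits satisfy \eqref{packing}, and $y_\infty$ is a critical packing.

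Finally, $X=\ell^{1-\ri\beta}y$ and $\ell\sim k^{-1}\log t$. This gives the last assertion of Theorem \ref{main}, with the rotated packing $\omega=k^{\ri\beta}y_\infty$.\qed

\appendix

\section{Estimates for interaction terms}

\begin{lem}\label{sums}
Let $d(X)\ge1$. The constants in (a), (b) and (c) do not depend on $N$.

(a) For each $s>0$, $\sum_j\rho_j^s\le C_s$. Also $\sum_{j:|x-x_j|\ge R}\rho_j(x)\lesssim e^{-kR/2}$.

(b) For $i\ne j$, $\int\tilde\rho_i\rho_i\rho_j\lesssim q_{ij}$. For each $j$, $\sum_{i\ne j}\int\rho_i\rho_j\lesssim q^{1/4}$.

(c) The bounds \eqref{small} hold.

(d) If $N\ge2$, then $\|\Theta\|\le C_N\,dq$.
\end{lem}

\begin{proof}
Part (a) holds because a ball of radius $R\ge1$ contains $O(R^2)$ centers. The two distances from $x$ to $x_i$ and $x_j$ have sum at least $r_{ij}$, and one of them is at least $r_{ij}/2$. Hence
\begin{equation}\label{product}
\rho_i\rho_j\lesssim q_{ij}.
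\end{equation}
This gives the first bound in (b). It also gives $\int\rho_i\rho_j\lesssim q_{ij}^{1/2}\le q^{1/4}\rho_i(x_j)^{1/4}$, which can be summed over $i$ by (a).

For (c), let $\Omega=\sum_{i<j}(\rho_i\rho_j)^{4/3}$. By \eqref{product},
\[
\int\Omega\lesssim\sum_{i<j}q_{ij}^{5/4}\lesssim q^{1/4}W.
\]
Since $\tilde\rho_i\rho_j\lesssim(\rho_i\rho_j)^{9/10}$, the Cauchy-Schwarz inequality and (a) give $\tilde\Theta^2\lesssim\Omega$. In a term of $\Xi(x)$, call $n$ the index whose center is farthest from $x$, and $i,j$ the other two. Then $\rho_n^{2/3}\le(\rho_i\rho_j)^{1/3}$, so this term is at most
\[
\rho_i\rho_j\tilde\rho_n\lesssim(\rho_i\rho_j)^{4/3}\rho_n^{1/4}.
\]
By (a), $\Xi\lesssim\Omega$. This proves the first bound in \eqref{small}. The second one follows from (b) and from $\Theta\sum_j\tilde\rho_j=\Xi+2\sum_{i\ne j}\tilde\rho_i\rho_i\rho_j$.

For (d), we use \eqref{product} on $B(x_i,r_{ij})$ and $\rho_i\le q_{ij}$ outside this ball. This gives $\|\rho_i\rho_j\|\lesssim r_{ij}q_{ij}\lesssim dq$.
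\end{proof}

\section{Proof of the well-posedness result}\label{appB}

We use the local theory in $H^2_*$, see \cite[Theorem 1.2]{BC} with background $e_3$ (the size of $h$ plays no role there), and also \cite{DM}. It states that a datum in $H^2_*$ generates a maximal solution in $C([0,T),H^2_*)$, and that $\|u(t)\|_{H^2}\to\infty$ as $t\to T$ if $T<\infty$. As in Struwe's theory of the harmonic map flow \cite{Struwe}, the quantity to control is the space-time $L^4$ norm of $\nabla m$. Constants may depend on $\alpha$ and $N$.

\emph{Step 1: difference of two solutions.} Equation \eqref{llg} can be written
\[
\partial_tm=\alpha\Delta m+\operatorname{div}(m\times\nabla m)+\alpha|\nabla m|^2m-(\alpha P_m+m\times{})(2\nabla\times m+hu).
\]
Let $m,\tilde m$ be strong solutions, $z=m-\tilde m$ and $g=1+|\nabla m|+|\nabla\tilde m|$. Since $(m\times\partial_lz)\cdot\partial_lz=0$,
\[
\frac12\frac d{dt}\|z\|^2+\alpha\|\nabla z\|^2\lesssim\int g|z||\nabla z|+g^2|z|^2.
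\]
We use $\|z\|_{L^4}^2\lesssim\|z\|\,\|\nabla z\|$, Young's inequality and Gronwall's lemma. For $s\le t$, we get
\begin{equation}\label{difference}
\|z(t)\|\le\|z(s)\|\exp\Big(C\int_s^t1+\|\nabla m\|_{L^4}^4+\|\nabla\tilde m\|_{L^4}^4\Big).
\end{equation}
The integral is finite for strong solutions, by the Ladyzhenskaya inequality. This proves uniqueness.

\emph{Step 2: data in $H^2_*$.} Let $m_0\in H^2_*$ with $\cE(m_0)\le2\delta_*$. By \eqref{diss} and \eqref{choice}, $m(t)$ has an $\eps_0$-decomposition for every $t<T$. By \eqref{equiv} and Lemma \ref{elliptic},
\begin{equation}\label{apriori}
\|u\|_{H^1}\lesssim1,\qquad\|u\|_{H^2}^2+\|\nabla m\|_{L^4}^4\lesssim1+\|\tau\|^2,\qquad\alpha\int_0^T\|\tau\|^2\le2\delta_*.
\end{equation}
We apply \eqref{difference} with $\tilde m=m(\cdot+s')$, divide by $s'$ and let $s'\to0$. Since $\|\partial_tm\|^2=(1+\alpha^2)\|\tau\|^2$, this gives \eqref{smoothing} for $0\le s\le t<T$ with $t\le s+1$. So $\|\tau\|$ and $\|u\|_{H^2}$ are bounded on bounded time intervals, and $T=\infty$.

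\emph{Step 3: data in $H^1_*$.} Let $\cE(m_0)\le\delta_*$, and let $m_0^n\in H^2_*$ converge to $m_0$ in $H^1$. For large $n$, Step 2 applies with the same $N$. By \eqref{apriori}, the solutions $u^n$ are bounded in $L^\infty H^1\cap L^2H^2\cap H^1L^2$ on every bounded time interval. By \eqref{difference}, they converge in $C_\loc(\R_+,L^2)$. The terms of \eqref{llg} are products of $Lu^n$, which converges weakly, with bounded functions of $m^n$, which converge almost everywhere along a subsequence. So the limit $m$ solves \eqref{llg}. It is a strong solution, because $L^2H^2\cap H^1L^2$ embeds in $C^0H^1$.

For almost every $s>0$, we have $m(s)\in H^2_*$ and $\cE(m(s))\le\delta_*$. By uniqueness, $m$ coincides on $[s,\infty)$ with the solution of Step 2 issued from $m(s)$. Hence $m\in C((0,\infty),H^2_*)$, and \eqref{smoothing} holds. This completes the proof of Theorem \ref{cauchy}.\qed

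\end{document}
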